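\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,a4,parskip}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\R}{\mathfrak{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Criterion}[Theorem]{Criterion}
\newtheorem{Corollary}[Theorem]{Corollary}

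\begin{document}

\title{Modular curves and cycles on Fermat varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14C30; Secondary 11F80, 11G18, 14C25, 14J70.}
\keywords{Fermat variety, integral Hodge conjecture, modular curve, Hecke correspondence}

\begin{abstract}
Let $m=2^a3^b\ell^c$ for a prime $\ell\equiv 3\bmod 4$. We prove the Hodge conjecture with coefficients in $\Z[1/2m]$ for the Fermat varieties of degree $m$ in all dimensions, and for all powers of the Fermat Jacobian. The classes which are missed by the standard cycles are obtained from Pfaffians of Hecke correspondences on modular curves. Their denominators are controlled by Galois representations.
\end{abstract}

\maketitle

\section{Introduction}

The complex Fermat variety of degree $m$ and dimension $n$ is the hypersurface
\[
X^n_m:\;\;\;\{x_0^m+\dots+x_{n+1}^m=0\}\subset\PP^{n+1}.
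\]
Its Hodge classes can be listed in terms of characters of the group of diagonal automorphisms. It is much harder to find algebraic cycles which generate them, especially if one keeps track of denominators.

For surfaces of degree prime to $6$, the lines suffice over $\Z$. This was proved by Sch\"utt, Shioda and van Luijk for $m\leq100$ \cite{SSL} and by Degtyarev in general \cite{De}. In higher dimension, the lattice spanned by the linear subspaces is studied in \cite{DS}. The integral Hodge conjecture has been verified for the quartic and quintic fourfolds \cite{AMV}, and for the sextic fourfold after inverting $6$ \cite{BFLV}.

Beyond linear subspaces there are the \emph{standard cycles} of Aoki \cite{A2}, which reflect the multiplication formula of the gamma function. They do not account for all Hodge characters once $m$ is divisible by two of the numbers $3,4,5,7,11,\dots$, that is, by two odd primes or by $4$ and an odd prime. This gap was discovered by Yamamoto for Gauss sums \cite{Ya}, and its structure is well understood \cite{Ku,A1,Das,An}. Cycles in the gap have been found case by case. Thus Aoki obtained the rational Hodge conjecture for the degrees $2^a3^b5^c$ and $2^a3^b7^c$ \cite{A3}, and Miranda, Movasati, Rufino and Villaflor for all degrees below $65$ except $44$, $51$ and $52$ \cite{MMRV}. A recent preprint \cite{OAI} proves the rational Hodge conjecture for CM abelian varieties, and hence for all Fermat varieties.

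This leaves the question which denominators are needed. Even for abelian varieties they cannot be avoided in general \cite{EGS}. Our main result confines them to the divisors of $2m$ for a family of degrees which involves infinitely many independent classes in the gap.

\begin{Theorem}\label{thm}
Let $\ell\equiv3\bmod4$ be a prime and $m=2^a3^b\ell^c$ with $a,b,c\geq0$. Let $Y$ be a Fermat variety of degree $m$, a product of such varieties, or a power of the Jacobian of $X^1_m$. Then every integral Hodge class on $Y$ is the class of an algebraic cycle with coefficients in $\Z[1/2m]$.
\end{Theorem}

The proof constructs the cycles and does not use \cite{OAI}. It says nothing at the primes dividing $2m$, so we do not claim the integral Hodge conjecture itself. The restriction on the degree is discussed in section \ref{s:ex}.

Here is an outline of the construction. Let a finite group act on a curve $X$, and let $P$ be the summand of $H^1(X)$ cut out by an idempotent of the group ring. An algebraic correspondence identifies the determinant of $P$ with an eigenspace of a Fermat variety, whose character lists the local monodromy exponents (Theorem \ref{Thm:det}). We apply this to the modular curves $X(3\ell)$ and $X(4\ell)$ and a Weil representation of $\SL_2(\F_\ell)$. The exponents at the cusps then run through the quadratic residues modulo $\ell$, and the resulting character lies in the gap. On the other hand, Hecke correspondences provide alternating forms on $P$. If one of them is perfect at a prime $\lambda$, then its Pfaffian is an algebraic generator of the determinant at $\lambda$. The only obstruction is a modular form with complex multiplication modulo $\lambda$ (Criterion \ref{Crit}). In section \ref{s:level} we choose $P$ so that no such form occurs. The proof of Theorem \ref{thm} is completed in section \ref{s:proof}.

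The determinant construction has a long history. For characters of rank one it rests on the argument with symmetric products in Deligne's proof of the product formula for $\e$-factors. Schoen used this geometry to produce algebraic cycles \cite{Sch}, and the corresponding formula for periods is found in \cite{ST}. We give a full proof because we need integral coefficients. The link between Weil representations and forms with complex multiplication goes back to Hecke \cite{He}; see also \cite{LL}.

\section{Preliminaries on correspondences and symmetric powers}\label{s:prelim}

All varieties are complex. Until the proof of Theorem \ref{thm}, we assume that $m$ is divisible by $4$, and we fix a prime $\lambda\nmid m$. Let $\OO$ be a complete discrete valuation ring of characteristic zero with residue field $\bar\F_\lambda$ which contains the roots of unity of order $\#\SL_2(\Z/m\Z)$. We identify the roots of unity of order prime to $\lambda$ in $\C$ with those in $\OO$, and call $a\in\Q/\Z$ the \emph{exponent} of $\exp(2\pi ia)$. For such a root of unity $\zeta\neq1$, the element $\zeta-1$ is a unit in $\OO$.

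Cycles and cohomology have coefficients in $\OO$. For a smooth projective variety $Y$ we write $H^*(Y)$ for the cohomology modulo torsion. By a \emph{motive} we mean a pair $M=(Y,p)$, where $p$ is an algebraic correspondence which acts on $H^*(Y)$ as an idempotent of degree zero. Its image is denoted by $H(M)$. Correspondences with the same action are identified. The dual $M^\vee$ is given by the transpose $p^t$, and tensor products come from products of varieties.

We write $M\approx N$ if there are mutually inverse algebraic correspondences between $H(M)$ and $H(N)$, where we allow a shift of degrees. If both modules have rank one, this holds as soon as there are algebraic cycles which induce perfect pairings
\begin{equation}\label{eq:pair}
H(M)\otimes H(N^\vee)\to\OO,\qquad H(M^\vee)\otimes H(N)\to\OO.
\end{equation}
Indeed, these cycles give maps in both directions whose composite is multiplication by a unit. In particular, the motives of rank one modulo $\approx$ form an abelian group $\mathfrak P$ under tensor product, with inverse $M\mapsto M^\vee$. We call $M$ \emph{trivial} if its class in $\mathfrak P$ vanishes. In that case $H(M)$ is generated by the class of an algebraic cycle.

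\subsection{Determinants}
Let $C,C'$ be smooth projective curves, possibly disconnected, and let $\varphi=\sum c_iZ_i$ be a $1$-cycle on $C\times C'$. Denote the normalisation of $Z_i$ by $\tilde Z_i$. We push forward
\begin{equation}\label{eq:divided}
\sum_{r_1+r_2+\dots=r}\;\prod_i c_i^{r_i}\;\Big[\prod_i\Sym^{r_i}\tilde Z_i\Big]
\end{equation}
to the smooth variety $\Sym^rC\times\Sym^rC'$ and call the result $\Sym^r\varphi$. This is the usual divided power of a cycle, cf.~\cite{MP}. The cycle $r!\Sym^r\varphi$ is the image of $\varphi^{\times r}$. Rationally, the cohomology of $\Sym^rC$ consists of the symmetric classes on $C^r$, and it follows that $\Sym^r\varphi$ acts on them as $\varphi^{\otimes r}$. Hence $\Sym^r$ is compatible with composition and transposition.

Now let $P=(C,p)$ be a motive such that $H(P)\subset H^1(C)$ has rank $r$. Then
\[
\det P=(\Sym^rC,\Sym^rp)
\]
has rank one, and its dual is $\det(P^\vee)$. The decomposition of $\Sym^r(C\sqcup C')$ into the products $\Sym^iC\times\Sym^{r-i}C'$ shows that
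\begin{equation}\label{eq:add}
\det(P\oplus P')\approx\det P\otimes\det P'.
\end{equation}
None of this requires $r!$ to be invertible in $\OO$.

\begin{Lemma}[Pfaffian]\label{Lem:Pf}
Assume that there is a correspondence $\TT=\TT^t$ on $C$ which maps $H(P)$ isomorphically onto $H(P^\vee)$, and $H(P^\vee)$ isomorphically onto $H(P)$. Then $\det P$ is trivial.
\end{Lemma}

\begin{proof}
The form $B(x,y)=\int_{\TT}x\times y$ on $H(P)$ is alternating and perfect. Thus $r=2k$, and the Pfaffian of $B$ in a basis $x_1,\dots,x_r$ is a unit. Let $D$ be one half of the image of $\TT$ in $\Sym^2C$. Formula (\ref{eq:divided}) gives a $k$-cycle $D^{[k]}$ on $\Sym^rC$ with $2^kk!\,D^{[k]}=\pi_*\TT^{\times k}$, where $\pi\colon C^r\to\Sym^rC$ is the quotient map. The class $y=\pi_*(x_1\times\dots\times x_r)$ lies in $H(\det P)$, and $\pi^*y$ is the alternating sum of the permutations of $x_1\times\dots\times x_r$. Therefore
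\[
\int_{D^{[k]}}y=\frac1{2^kk!}\sum_{\sigma\in S_r}\mathrm{sgn}(\sigma)\prod_{j=1}^kB(x_{\sigma(2j-1)},x_{\sigma(2j)})=\mathrm{Pf}(B).
\]
The same argument applies to $P^\vee$, so we have both pairings in (\ref{eq:pair}).
\end{proof}

We write $h^1(C)$ for the motive with cohomology $H^1(C)$. Its determinant is trivial, as one sees by taking the diagonal for $\TT$.

\section{Eigenspaces of Fermat varieties}\label{s:eigen}

Let $\alpha=(a_1,\dots,a_s)$ be a tuple of non-zero elements of $\frac1m\Z/\Z$ with sum zero. It defines a character of the group $\mu_m^s/\mu_m$ acting on $X_m^{s-2}$. The order of this group is invertible in $\OO$, so the character cuts out a motive $F(\alpha)$ with dual $F(-\alpha)$. For the empty tuple we take the motive of a point. It is classical that $F(\alpha)$ has rank one and lies in degree $s-2$. Moreover it is contained in the span of the rational Hodge classes if and only if
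\begin{equation}\label{eq:Hodge}
\sum_i(\!(ta_i)\!)=0\quad\text{ for all }t\in(\Z/m\Z)^*,
\end{equation}
see \cite{Sh}. Here $(\!(x)\!)=x-\frac12$ for $0<x<1$ and $(\!(0)\!)=0$, extended periodically.

Let $T_s=(\C^*)^s/\C^*$ with coordinates $u_i=x_i^m$, and let $U_s\subset T_s$ be defined by $\sum u_i=0$. Denote by $\LL_\alpha$ the local system of rank one on $T_s$ with monodromy exponent $a_i$ around $u_i=0$. Then
\begin{equation}\label{eq:clean}
H_c^*(T_s,\LL_\alpha)=0,\qquad H^*_c(U_s,\LL_\alpha)\cong H(F(\alpha))\cong H^*(U_s,\LL_\alpha).
\end{equation}
The vanishing holds because $\zeta-1$ is a unit for each of the monodromies $\zeta$. The first isomorphism holds because the eigensheaf on the quotient $\PP^{s-2}$ of $X_m^{s-2}$ has zero stalks outside $U_s$. The second follows by duality.

All our correspondences with Fermat varieties arise from the next lemma. We say that a motive $M=(Y,p)$ \emph{covers} a local system $\LL$ of rank one on a smooth variety $U$ if the following holds. There are a dense open set $Y^\circ\subset Y$, a finite flat map $Y^\circ\to U$ of degree prime to $\lambda$ and a trivialisation of $\LL$ over $Y^\circ$, such that the induced map $H_c^*(U,\LL)\to H^*(Y)$ has image in $H(M)$. For instance, $F(\alpha)$ covers $\LL_\alpha$ on $U_s$.

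\begin{Lemma}\label{Lem:cycle}
Let $M$ be a motive of rank one which covers $\LL$ on $U$. Let $N$ be a tensor product of motives $F(\alpha)$, and let $(V,\KK)$ be the corresponding product of the pairs $(U_s,\LL_\alpha)$. Let $Z\subset U$ be a smooth closed subvariety and $f\colon Z\to V$ a morphism with $\LL|_Z\cong f^*\KK$. Assume that
\[
\int_Zy\cup f^*x\in\OO^*\quad\text{ for some }\;y\in H_c^*(U,\LL),\;\; x\in H^*(V,\KK^{-1}).
\]
Then an algebraic cycle induces a perfect pairing $H(M)\otimes H(N^\vee)\to\OO$.
\end{Lemma}

\begin{proof}
Let $X$ be the product of Fermat varieties underlying $N$, and let $X^\circ$ be the preimage of $V$. The scheme $W=Y^\circ\times_UZ\times_VX^\circ$ is closed in $Y^\circ\times X$. It is finite and flat over $Z$ of degree prime to $\lambda$. On $W$, the trivialisations of $\LL$ and $\KK$ differ by a locally constant function with values in $\OO^*$. We weight the fundamental cycle of $W$ by this function and take the closure in $Y\times X$. By (\ref{eq:clean}), the class $x$ defines an element of $H(N^\vee)$, while $y$ defines an element of $H(M)$ with compact support in $Y^\circ$. The value of our cycle on these two elements is $\deg(W/Z)\int_Zy\cup f^*x$, which is a unit.
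\end{proof}

The first application is an integral form of the join construction of \cite{Ran,Sh}.

\begin{Lemma}\label{Lem:join}
If $\alpha*\beta$ is the concatenation of two tuples, then $F(\alpha*\beta)\approx F(\alpha)\otimes F(\beta)$.
\end{Lemma}

\begin{proof}
Let $s,t\geq2$ be the lengths and $d=s+t-2$. Write the coordinates on $U=U_{s+t}$ as $(u,v)$, and let $Z\subset U$ be given by $\sum u_i=0$. This is a trivial $\C^*$-bundle over $V=U_s\times U_t$, and $\LL_{\alpha*\beta}|_Z$ is the pull-back of $\LL_\alpha\boxtimes\LL_\beta$. The complement of $Z$ is $(T_s\setminus U_s)\times(T_t\setminus U_t)$. By (\ref{eq:clean}), its cohomology with compact support and coefficients in $\LL_{\alpha*\beta}$ lies in degree $d$. Hence the restriction from $H^d_c(U,\LL_{\alpha*\beta})$ to $H^d_c(Z,\LL_{\alpha*\beta})$ is onto. The latter group is dual to $H^{d-2}(Z,\LL^{-1}_{\alpha*\beta})$, which is free of rank one and comes from $V$. Thus Lemma \ref{Lem:cycle} gives the first pairing in (\ref{eq:pair}). The second is obtained from $-\alpha$ and $-\beta$.
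\end{proof}

Let $\A$ be the free abelian group on the symbols $[a]$ for $a\in\frac1m\Z/\Z$, and let $\A_0$ be the kernel of $[a]\mapsto a$. By Lemma \ref{Lem:join}, there is a homomorphism
\[
\Phi\colon\A_0\to\mathfrak P,\qquad [a_1]+\dots+[a_s]\mapsto F(a_1,\dots,a_s),\qquad[0]\mapsto0.
\]
Its kernel contains all $[a]+[-a]$, since $X^0_m$ is a finite set. We define the group of \emph{algebraic relations}
\[
\R=\ker\Phi+\Z\,[\tfrac12]\subset\A.
\]
As $2[\frac12]\in\ker\Phi$, we have $\R\cap\A_0=\ker\Phi$. Our aim is to show that $\R$ contains every solution of (\ref{eq:Hodge}).

\section{Determinants of covers of curves}\label{s:det}

Let $C$ be a connected smooth projective curve of genus $g$, and let $D=x_1+\dots+x_s$ be a reduced divisor. Let $\LL$ be a local system of rank one on $C^\circ=C\setminus D$ of finite order prime to $\lambda$, with exponents $0\neq a_i\in\frac1m\Z/\Z$ at the points $x_i$. It defines a cyclic cover $\tilde C\to C$ and an eigenspace $h^1(\LL)$ in $h^1(\tilde C)$.

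\begin{Proposition}\label{Prop:rank1}
We have $\det h^1(\LL)\approx F(a_1,\dots,a_s)$.
\end{Proposition}

\begin{proof}
The case of trivial $\LL$ was settled after Lemma \ref{Lem:Pf}. Otherwise $h^1(\LL)$ has rank $r=2g-2+s$, and we may assume that $r>0$. The exterior tensor power $\LL^{\boxtimes r}$ descends to a local system $\LL^{(r)}$ on $U=\Sym^rC^\circ$. It is covered by $\det h^1(\LL)$ through the map $\Sym^r\tilde C\to\Sym^rC$, because the pull-back of a class to $\tilde C^r$ lies in the given eigenspace for each factor. Consider the Abel--Jacobi map $U\to\Pic^r(C)$, and let $Z$ be its fibre over $K_C+D$.

Assume first that $s>0$, so that $s\geq2$. The fibre over a line bundle $L$ consists of the sections which vanish at no $x_i$, up to scalars. Evaluation at $D$ maps this fibre to $T_s$. The restriction of $\LL^{(r)}$ is the pull-back of $\LL_\alpha$ for $\alpha=(a_1,\dots,a_s)$, since both have the same monodromy around each of the removed hyperplanes of $|L|$. If $L\neq K_C+D$, then $H^1(L(-D))=0$. Thus the fibre is a bundle of affine spaces over $T_s$, and its cohomology with compact support vanishes by (\ref{eq:clean}). It follows that
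\[
H_c^*(U,\LL^{(r)})\cong H_c^*(Z,\LL^{(r)}).
\]
By the residue theorem and Riemann--Roch, $Z$ is a bundle of affine spaces over $U_s$. Poincar\'e duality on $Z$ now provides classes $x,y$ as in Lemma \ref{Lem:cycle}.

If $s=0$, then $Z=\PP^{g-1}$, and $U\setminus Z$ is a $\PP^{g-2}$-bundle over the complement of a point in $\Pic^r(C)$. The system $\LL^{(r)}$ comes from a non-trivial local system on $\Pic^r(C)$. This has no cohomology, so on the complement of the point its cohomology with compact support lies in degree one. Hence $H_c^{2g-1}(U\setminus Z,\LL^{(r)})=0$, and $H^{2g-2}(U,\LL^{(r)})$ surjects onto $H^{2g-2}(Z)$. Again Lemma \ref{Lem:cycle} applies, with $V$ a point.

In both cases, the second pairing in (\ref{eq:pair}) is obtained from $\LL^{-1}$.
\end{proof}

We recover the relations which correspond to Aoki's standard cycles.

\begin{Corollary}\label{Cor:dist}
For $k\mid m$ and $a\in\frac1m\Z/\Z$, we have $\;\sum_{j=0}^{k-1}[a+j/k]\equiv[ka]\bmod\R$.
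\end{Corollary}

\begin{proof}
If $ka=0$, both sides lie in $\R$. Otherwise let $\LL$ be the local system on $\PP^1$ with exponent $a$ at the $k$-th roots of unity and $-ka$ at infinity. Pushing it forward by $x\mapsto x^k$, we find $h^1(\LL)=\bigoplus_{j=1}^{k-1}h^1(\LL_j)$, where $\LL_j$ has exponents $j/k,\ a,\ -a-j/k$ at $0,1,\infty$. By (\ref{eq:add}) and Proposition \ref{Prop:rank1},
\[
k[a]+[-ka]\equiv\sum_{j=1}^{k-1}\big([j/k]+[a]+[-a-j/k]\big)\mod\R.
\]
The claim follows from $[-b]\equiv-[b]$ and $[\frac12]\equiv0$.
\end{proof}

Now let a subquotient $G$ of $\SL_2(\Z/m\Z)$ act faithfully on a connected smooth projective curve $X$, with all stabilisers of order dividing $m$. The order of $G$ may be divisible by $\lambda$. A finitely generated projective $\OO[G]$-module $E$ defines a motive $h^1(E)=\Hom_G(E,h^1(X))$. For an idempotent $e$, we have $h^1(\OO[G]e)=e\,h^1(X)$. The module $E$ also defines a local system on $X/G$ outside the branch points. Let
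\[
\delta(E)=\sum[a]\in\A_0,
\]
where $a$ runs through the exponents of all eigenvalues of its local monodromies, with multiplicity. The exponents add up to zero because the product of the determinants of the local monodromies is one.

\begin{Theorem}\label{Thm:det}
The class of $\det h^1(E)$ in $\mathfrak P$ equals $\Phi(\delta(E))$.
\end{Theorem}

\begin{proof}
Both sides are additive in $E$. By Brauer induction for projective modules \cite[\S17.2]{Se}, their Grothendieck group is generated by modules induced from projective modules over nilpotent subgroups. An indecomposable projective module over a nilpotent group is induced from an irreducible representation of the prime-to-$\lambda$ factor, and such a representation is monomial. Hence we may assume that $E=\Ind_H^G\chi$ for a subgroup $H$ of order prime to $\lambda$ and a character $\chi\colon H\to\OO^*$.

In this case $h^1(E)=h^1(\LL)$ for a local system $\LL$ of rank one on an open subset of $X/H$, whose push-forward is the local system attached to $E$. Consider a point of $X/H$ with ramification index $k$ over $X/G$, at which $\LL$ has exponent $b$. It contributes $\sum_{ka=b}[a]$ to $\delta(E)$. By Corollary \ref{Cor:dist}, this is congruent to $[b]$ modulo $\R$. Since $\R\cap\A_0=\ker\Phi$, the theorem follows from Proposition \ref{Prop:rank1}.
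\end{proof}

\section{Modular Pfaffian technique}\label{s:tech}

Let $\nu\in\{3,4\}$, and let $\ell\neq\nu$ be a prime with $\ell\equiv3\bmod4$. Assume that $N=\nu\ell$ divides $m$. We put
\[
K=\Q(\sqrt{-\ell}),\qquad K'=\Q(\sqrt{-\nu}),
\]
with quadratic characters $\chi_K$ and $\chi_{K'}$. Let $\XX$ be the full modular curve of level $N$. It has $\varphi(N)$ components and carries commuting actions of $\GL_2(\Z/N\Z)$ and of the Hecke operators $T_p$ for $p\nmid N$. The group $\SL_2(\Z/N\Z)$ preserves each component, and we fix one component $X=X(N)$.

Let $\tau=\mathrm{diag}(1,-1)$. We shall need the anti-involution
\[
\iota(g)=\tau g^{-1}\tau,\qquad\iota\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}d&b\\c&a\end{pmatrix}
\]
of $\SL_2(\Z/N\Z)$. Let $e\in\OO[\SL_2(\Z/N\Z)]$ be an idempotent with $\iota(e)=e$. Denote by $\mathbb T$ the commutative $\OO$-algebra generated by the $T_p$ and the scalar matrices acting on $eH^1(\XX)$. Every maximal ideal $\mathfrak m$ of $\mathbb T$ comes from a cuspidal eigenform of weight two. Hence it gives rise to a semisimple Galois representation
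\[
\sigma_{\mathfrak m}\colon\mathrm{Gal}(\bar\Q/\Q)\to\GL_2(\bar\F_\lambda),\qquad\tr\sigma_{\mathfrak m}(\mathrm{Frob}_p)=T_p\bmod\mathfrak m\quad(p\nmid N\lambda).
\]

\begin{Criterion}\label{Crit}
Assume that no $\sigma_{\mathfrak m}$ is isomorphic to its twist by $\chi_K$ or by $\chi_{K'}$. Then $\det(e\,h^1(X))$ is trivial.
\end{Criterion}

\begin{proof}
Let $S$ be the set of primes $p\neq\lambda$ which are inert in both $K$ and $K'$. These are the primes $p\nmid N\lambda$ with $p\equiv-a_p^2\bmod N$ for some $a_p$.

We claim that no maximal ideal $\mathfrak m$ contains $T_p$ for all $p\in S$. Otherwise $\sigma=\sigma_{\mathfrak m}$ satisfies $(1-\chi_K)(1-\chi_{K'})\tr\sigma=0$ by Chebotarev's theorem. Thus
\[
\sigma\oplus(\sigma\otimes\chi_K\chi_{K'})\quad\text{ and }\quad(\sigma\otimes\chi_K)\oplus(\sigma\otimes\chi_{K'})
\]
have the same trace. An irreducible constituent of $\sigma$ occurs once or twice on the left. Since $\lambda$ is odd and the traces of irreducible representations are linearly independent, it also occurs on the right. If $\sigma$ is irreducible, this is one of the excluded isomorphisms. If $\sigma$ is a sum of two characters, their ratio is $\chi_K$ or $\chi_{K'}$, which is excluded as well. This proves the claim.

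There are finitely many maximal ideals, and the residue field is infinite. Hence some finite sum $t=\sum_{p\in S}c_pz_pT_p$ with $c_p\in\OO$ is a unit in $\mathbb T$, for any prescribed invertible scalar matrices $z_p$.

For $p\in S$, let $\TT_p$ be the correspondence on $X$ given by the $\Gamma(N)$-double coset of integral matrices of determinant $p$ which are congruent to $a_p\tau$ modulo $N$. The adjugates of these matrices are congruent to $-a_p\tau$. As $-1$ acts trivially on the upper half plane, $\TT_p^t=\TT_p$. For a suitable choice of $z_p$, the correspondence $\tau z_pT_p$ on $\XX$ preserves each component and restricts to $\TT_p$ on $X$. Hence $\tau t$ restricts to the symmetric correspondence $\TT=\sum c_p\TT_p$.

The condition $\iota(e)=e$ means that $e^t=\tau e\tau$. So $\tau$ exchanges $eH^1(\XX)$ and $e^tH^1(\XX)$, and $t$ is bijective on both. Therefore $\TT$ exchanges $eH^1(X)$ and $e^tH^1(X)$ bijectively, and Lemma \ref{Lem:Pf} applies.
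\end{proof}

\section{Modular curves of level $3\ell$ and $4\ell$}\label{s:level}

We keep the notation of the previous section. Let $Q_p$ be the set of non-zero squares modulo $p$, and let $\A_{<N}\subset\A$ be generated by the symbols $[a]$ with $a$ of order less than $N$. This section is devoted to the following relation.

\begin{Theorem}\label{Thm:gap}
We have $\;\sum_{q\in Q_\ell}[1/\nu+q/\ell]\in\R+\A_{<N}$.
\end{Theorem}

\subsection{Weil representations}\label{ss:Weil}
Let $p\mid N$ be odd, so $p\equiv3\bmod4$. We recall part of the character table of $\SL_2(\F_p)$, see \cite{Bo}. Let $T^+$ and $T^-$ be the split and the non-split torus, of orders $p-1$ and $p+1$. A character $\theta$ of $T^\pm$ gives a class function $\rho_\theta=\rho_{\theta^{-1}}$ with the values
\[
\rho_\theta(z)=(p\pm1)\theta(z),\qquad\rho_\theta(zw)=\pm\theta(z),\qquad\rho_\theta(t)=\pm(\theta(t)+\theta(t)^{-1}).
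\]
Here $z$ is central, $w\neq1$ is unipotent and $t\in T^\pm$ is not central; the values on all other classes are zero. If $\theta^2\neq1$, then $\rho_\theta$ is an irreducible character, and each primitive $p$-th root of unity occurs once as an eigenvalue of $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. For the character $\theta_0$ of order two, $\rho_{\theta_0}$ is the sum of two \emph{Weil representations} of degree $(p\pm1)/2$. On one of them, the non-zero exponents of $u$ are the $q/p$ with $q\in Q_p$. On the other, they are the negatives of these.

Let $\Lambda$ be the group of characters of $T^\pm$ of $\lambda$-power order. The central idempotent which belongs to the constituents of the $\rho_\theta$ with $\theta\in\theta_0\Lambda$ is
\[
b_p^\pm=\frac1{2p\,\#T^\pm}\sum_{g}\sum_{\theta\in\theta_0\Lambda}\rho_\theta(g^{-1})\,g.
\]
By the above values, each inner sum is divisible by $\#\Lambda$. Hence $b_p^\pm$ has coefficients in $\OO$. Let $e_p^\pm$ be the product of $b_p^\pm$ with the idempotent of the character $u\mapsto\exp(2\pi i/p)$ of $\langle u\rangle$. It has the following properties.
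\begin{enumerate}[(i)]
\item It is fixed by $\iota$, because $\iota$ fixes $u$ and $-1$ and preserves traces.
\item The element $-1$ acts on $e_p^\pm$ by $\theta_0(-1)=\mp1$.
\item The exponents of $u$ on $\OO[\SL_2(\F_p)]e_p^\pm$ are given by
\[
\sum_{q\in Q_p}[q/p]+k\sum_{j=1}^{p-1}[j/p]+k'[0]
\]
with $k=(\#\Lambda-1)/2$ and some $k'\geq0$.
\end{enumerate}

\subsection{Choice of the idempotent}
Let $p_0\in\{2,3\}$ be the prime dividing $\nu$. Our choice depends on its behaviour in $K$.

For $\nu=3$, let $\Gamma=\SL_2(\Z)$. We take $e=e_3^+e_\ell^+$ if $3$ is inert in $K$, and $e=e_3^-e_\ell^-$ if $3$ splits.

For $\nu=4$, let $\Gamma=\Gamma_0(2)$. This group is generated by $u$ and $v=\left(\begin{smallmatrix}1&0\\-2&1\end{smallmatrix}\right)$, subject only to the condition that $(uv)^2=-1$ is central of order two. Define a character $\e$ of $\Gamma$ by
\[
\e(u)=i,\qquad\e(v)=\begin{cases}1,&\text{ if $2$ is inert in $K$,}\\-1,&\text{ if $2$ splits in $K$.}\end{cases}
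\]
Then $\e(-1)=-1$. Since $X(4)$ has genus zero, $\Gamma(4)$ is generated by the $\Gamma$-conjugates of $u^4$ and $v^2$. Thus $\e$ is a character of the group $\Gamma/\Gamma(4)$ of order $16$. Its idempotent $e_\e$ is fixed by $\iota$, because $\iota$ fixes $u$ and $v$. We take $e=e_\e e_\ell^+$.

In all cases $\iota(e)=e$, and $-1$ acts trivially on $e$. Hence $e$ defines a projective module $E$ over $G=\Gamma/\pm\Gamma(N)$ with $h^1(E)=e\,h^1(X)$.

\subsection{Local Galois representations}
Fix a maximal ideal $\mathfrak m$ of $\mathbb T$ and write $\sigma=\sigma_{\mathfrak m}$. For a prime $p\mid N$, let $\sigma_p$ be the semisimplification of its restriction to a decomposition group. We say that $\sigma_p$ has \emph{type $+$} if it is a sum of two characters with ramified ratio, and \emph{type $-$} if it is irreducible.

\begin{Lemma}\label{Lem:local}
\begin{enumerate}[(i)]
\item If $e$ has the factor $e_p^\pm$, then $\sigma_p$ has type $\pm$. Its restriction to inertia is a sum of two characters whose ratio has order two.
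\item If $\nu=4$, then $\sigma_2$ has type $+$ for $\e(v)=1$ and type $-$ for $\e(v)=-1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
As $eH^1(\XX)$ is torsion-free, $\mathfrak m$ comes from a cuspidal automorphic representation $\pi$ which has a vector of level $N$ not killed by $e$. By Carayol's theorem \cite{Ca}, $\sigma_p$ is the semisimplified reduction of the Langlands parameter of $\pi_p$, up to duality and an unramified twist. For the local theory we refer to \cite{BH}.

$(i)$ Here $\pi_p$ has depth zero and contains a constituent of $\rho_\theta$ for some $\theta\in\theta_0\Lambda$. For $T^+$, it is a principal series, and its parameter is a sum of two tame characters. For $T^-$, it is supercuspidal, and its parameter is induced from a tame character of the unramified quadratic extension. In either case the ratio of the two characters on inertia has the same order as $\theta$. Its reduction modulo $\lambda$ therefore has order two. In particular, the induced representation remains irreducible.

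$(ii)$ The representation $\pi_2$ contains a character of $1+2M_2(\Z_2)$ which is trivial modulo $4$ and agrees with $\e$ on $\Gamma(2)/\Gamma(4)$. Write it as $1+2x\mapsto(-1)^{\tr(\beta x)}$ with $\beta\in M_2(\F_2)$. Evaluating at $-1$, $u^2$ and $v$, we see that $\beta$ has characteristic polynomial $t^2+t$ if $\e(v)=1$, and $t^2+t+1$ if $\e(v)=-1$. In both cases the central character of $\pi_2$ takes the value $-1$ at $-1$.

In the first case $\pi_2$ contains a split fundamental stratum, so it is not supercuspidal \cite[14.2]{BH}. Nor is it a twist of the Steinberg representation, whose central character is a square. Thus its parameter is $\mu_1\oplus\mu_2$ with $(\mu_1/\mu_2)(-1)=\mu_1\mu_2(-1)=-1$. The ratio stays ramified modulo $\lambda$.

In the second case $\pi_2$ contains an unramified simple stratum. Hence it is supercuspidal and invariant under the unramified quadratic twist \cite[\S\S13--15, 20.3]{BH}. Its parameter is induced from a character $\mu$ of $\Q_2(\sqrt{-3})^*$, and $\mu(-1)=-1$. The ratio of $\mu$ and its conjugate takes the value $\mu(-1)=-1$ at $\sqrt{-3}$. So the induced representation remains irreducible modulo $\lambda$.
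\end{proof}

\subsection{Absence of complex multiplication}

\begin{Proposition}\label{Prop:noCM}
The representation $\sigma$ is isomorphic neither to $\sigma\otimes\chi_K$ nor to $\sigma\otimes\chi_{K'}$.
\end{Proposition}

\begin{proof}
Suppose that $\sigma\cong\sigma\otimes\chi_L$ for a quadratic field $L$. Then $\sigma$ is induced from a character $\phi$ of $\mathrm{Gal}(\bar\Q/L)$. If $p$ splits in $L$, then $\sigma_p$ is reducible, so it does not have type $-$. If $p$ is inert, then $\sigma_p$ is invariant under the unramified quadratic twist, so it does not have type $+$.

By Lemma \ref{Lem:local} and our choice of $e$, the prime $p_0$ rules out $L=K$. For $\nu=4$, the prime $\ell$ is inert in $K'=\Q(i)$ and rules out $L=K'$.

It remains to treat $\nu=3$ and $L=\Q(\sqrt{-3})$, where $\lambda\geq5$. Here we use a primitive cube root of unity $\zeta\in L$. Let $c$ be complex conjugation and regard $\xi=\phi/\phi^c$ as a character of the id\`ele class group of $L$. Then
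\begin{equation}\label{eq:unit}
\prod_w\xi_w(\zeta)=1.
\end{equation}
At a place $w\nmid\lambda$, the character $\xi_w$ has order at most two on the local units, by Lemma \ref{Lem:local} if $w\mid N$. Thus only the places above $\lambda$ contribute to (\ref{eq:unit}).

The weight is two and the level is prime to $\lambda$. By the theorems of Deligne and Fontaine \cite[Theorems 2.5, 2.6]{Ed}, the two characters of the inertia group at $\lambda$ which occur in $\sigma$ are therefore either $1,\omega$ or $\omega_2,\omega_2^\lambda$. Here $\omega$ and $\omega_2$ are the fundamental characters of levels one and two. Under class field theory they are injective on $\F_\lambda^*$ and $\F_{\lambda^2}^*$, respectively.

If $\lambda=w\bar w$ splits, we are in the first case, and $\xi_w(\zeta)$ has order three. Since $\xi^c=\xi^{-1}$ and $\zeta^c=\zeta^{-1}$, we have $\xi_{\bar w}(\zeta)=\xi_w(\zeta)$. If $\lambda=w$ is inert, then $\phi^c=\phi^\lambda$ on inertia, which forces the second case. Then $\phi_w(\zeta)$ has order three and $\xi_w(\zeta)=\phi_w(\zeta)^2$. Either way the product in (\ref{eq:unit}) has order three, a contradiction.
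\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:gap}]
The cover $X\to X/G$ has three branch points. The stabiliser of the cusp $\infty$ is generated by $u$ and has order $N$. The other stabilisers have orders $2$ and $3$ if $\nu=3$, and $2$ and $2\ell$ if $\nu=4$. All these orders divide $m$, so Theorem \ref{Thm:det} applies. By Criterion \ref{Crit} and Proposition \ref{Prop:noCM}, the motive $\det h^1(E)$ is trivial. Hence $\delta(E)\in\R$.

Only the cusp $\infty$ contributes exponents of order $N$. On the factor of $E$ at $p_0$, the only non-zero exponent of $u$ is $1/\nu$, and it occurs once. By \ref{ss:Weil}(iii) and $[-a]\equiv-[a]$, we obtain
\[
\pm\delta(E)\equiv\sum_{q\in Q_\ell}[1/\nu+q/\ell]+k\sum_{j=1}^{\ell-1}[1/\nu+j/\ell]\mod\R+\A_{<N},
\]
where the sign depends on the convention for the monodromy. By Corollary \ref{Cor:dist}, the last sum is congruent to $[\ell/\nu]-[1/\nu]\in\A_{<N}$.
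\end{proof}

\section{Generation of the Hodge classes}\label{s:proof}

We now assume that $m=2^a3^b\ell^c$ with $a\geq2$ and a prime $3<\ell\equiv3\bmod4$. Define
\[
\St\colon\A\to\Q^{(\Z/m\Z)^*},\qquad[x]\mapsto\big((\!(tx)\!)\big)_t.
\]
The counting argument in the next proof is a special case of the theory of the universal distribution \cite{Ku}.

\begin{Proposition}\label{Prop:kernel}
We have $\R=\ker\St$.
\end{Proposition}

\begin{proof}
The map $\St$ kills $[0]$, $[\frac12]$ and all $[x]+[-x]$. Modulo these, an element of $\R$ is given by a tuple $\alpha$ for which $F(\alpha)$ is trivial. Such a tuple satisfies (\ref{eq:Hodge}), so $\R\subset\ker\St$. The image of $\St$ has rank at least $\varphi(m)/2$. Indeed, for an odd Dirichlet character $\chi$ of conductor $f\mid m$, the sum $\sum_t\chi(t)(\!(t/f)\!)$ is a non-zero multiple of the Bernoulli number $B_{1,\chi}\neq0$. Hence it suffices to show that $\A/\R$ is generated by $\varphi(m)/2$ elements.

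Filter $\A/\R$ by the images of the groups $\A_{<d}$, and let $\mathrm{gr}_d$ be the graded piece generated by the elements of order $d$. For a prime power $p^k>1$, let $B_{p^k}$ be the free abelian group on the elements of order $p^k$ in $\Q/\Z$, divided by the sums over the fibres of multiplication by $p$ on this set. It is free of rank $\varphi(p^k)-\varphi(p^{k-1})$. Put $B_1=\Z$ and $B_d=\bigotimes_{p^k\| d}B_{p^k}$. Let $\kappa$ be the involution induced by $x\mapsto-x$. By Corollary \ref{Cor:dist}, there is a surjection
\begin{equation}\label{eq:gr}
B_d/(1+\kappa)\to\mathrm{gr}_d.
\end{equation}
We have $B_2=0$ and $B_3\cong B_4\cong\Z$ with $\kappa=-1$. For $k\geq2$ and $p^k\neq4$, the involution permutes the fibres freely, so $B_{p^k}$ is free over the group ring $\Z[\kappa]$. The group $\bigoplus_{d\mid m}B_d$ has rank $\varphi(m)$. It is a tensor product over the primes dividing $m$, and $\kappa$ has trace zero on the factor at $2$. Hence the ranks of the groups $B_d/(1+\kappa)$ add up to $\varphi(m)/2$.

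It remains to see that (\ref{eq:gr}) kills the torsion. There is none if a factor of $B_d$ is zero or free over $\Z[\kappa]$. For $d=3,4$, the quotient is $\Z$. For $d=\ell,12\ell$, it is $\Z[\F_\ell^*]/(1+\kappa)$, which is free as well. For $d=1$, it is generated by $[0]\in\R$. The remaining orders are $12$, $3\ell$ and $4\ell$. Each has the form $d=\nu p$ with $\nu\in\{3,4\}$ and a prime $p\equiv3\bmod4$, and then
\[
B_d/(1+\kappa)\cong B_p/(1-\kappa)\cong\Z^{Q_p}/(2,\dots,2).
\]
The torsion is generated by $\sum_{q\in Q_p}[1/\nu+q/p]$. This element vanishes in $\mathrm{gr}_d$ by Theorem \ref{Thm:gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
We may assume that $\ell>3$. Fix a prime $\lambda\nmid2m$. The quotient map $X^n_{4m}\to X^n_m$ has degree prime to $\lambda$, so it identifies the motives $F(\alpha)$ of degree $m$ with those attached to the same tuples in degree $4m$. By Proposition \ref{Prop:kernel} in degree $4m$, the motive $F(\alpha)$ is trivial whenever $\alpha$ satisfies (\ref{eq:Hodge}).

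Over $\OO$, the cohomology of a Fermat variety is the direct sum of the span of the powers of the hyperplane class and the modules $H(F(\alpha))$. On a product $Y$ of Fermat varieties, the $\OO$-span of the integral Hodge classes is saturated. It is therefore the sum of certain modules $H(F(\alpha_1)\otimes\dots\otimes F(\alpha_r))$, multiplied by powers of the hyperplane classes of the other factors. By the description of the Hodge types in \cite{Sh}, the condition is that $\alpha_1*\dots*\alpha_r$ satisfies (\ref{eq:Hodge}). By Lemma \ref{Lem:join}, each of these modules is generated by an algebraic class.

Next let $Y$ be a power of the Jacobian of $C=X^1_m$. The homology of $Y$ is the exterior algebra on $H_1(Y,\OO)$, which has a basis of eigenvectors coming from the copies of $C$. The $\OO$-span of the integral Hodge classes is generated by those monomials $v_1\wedge\dots\wedge v_r$ whose concatenated character satisfies (\ref{eq:Hodge}). Such a monomial is the image of $v_1\times\dots\times v_r$ under a sum map $C^r\to Y$. It is algebraic by the previous case.

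Thus an integral Hodge class $x$ lies in the $\OO$-span of the algebraic classes. Since $\OO$ is faithfully flat over $\Z_{(\lambda)}$, the order of $x$ modulo the algebraic classes is finite and prime to $\lambda$. This holds for every $\lambda\nmid2m$, so the order divides a power of $2m$.
\end{proof}

\section{Examples and remarks}\label{s:ex}

\subsection{Small levels}
Assume that $\lambda\nmid\ell^2-1$, so that the groups $\Lambda$ in \ref{ss:Weil} are trivial. The table gives the rank of $h^1(E)$ and the character $N\delta(E)$, up to sign and after removing zeros and pairs of opposite entries.
\[
\begin{array}{|c|c|l|}
\hline
N&\text{rank}&\text{character}\\
\hline\hline
12&0&(3,6,7,8)\\
28&2&(2,7,11,14,15,18,22,23)\\
33&0&(5,11,14,20,23,26)\\
44&2&(3,8,11,15,22,23,24,27,28,31,32,40)\\
\hline
\end{array}
\]
The first row is one of the exceptional divisor classes on Fermat surfaces, cf.~\cite{AS}. The last row is a class on the Fermat tenfold of degree $44$, the smallest degree left open in \cite{MMRV}.

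\subsection{The prime $5$}
Theorem \ref{thm} also holds for $\ell=5$. In the proof of Proposition \ref{Prop:kernel}, the torsion for $d=3\ell,4\ell$ is generated by the sum over any set of representatives of $\F_\ell^*/\pm1$. For $\ell=5$, it is killed by the Hodge characters $\frac1{15}(1,6,10,13)$ and $\frac1{20}(1,4,17,18)$. These belong to surfaces, so they lie in $\R$ by Lefschetz' theorem on $(1,1)$-classes.

\subsection{Other degrees}
Theorem \ref{Thm:gap} is valid for every $m$ divisible by $4$ and $N$, but in general it does not supply all relations. There are two difficulties. If $\ell\equiv1\bmod4$, then $u$ is conjugate to its inverse in $\SL_2(\F_\ell)$, so the exponents at the cusps do not single out representatives of $\F_\ell^*/\pm1$. If $\ell,\ell'>3$ are both congruent to $3$ modulo $4$, then quadratic reciprocity shows that the types which exclude both $\Q(\sqrt{-\ell})$ and $\Q(\sqrt{-\ell'})$ have opposite signs. Their product is odd and does not occur in weight two. For $\ell'=3$, we avoided this by using the roots of unity of $\Q(\sqrt{-3})$. We do not know whether Theorem \ref{thm} holds for all degrees.

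\end{document}
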